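\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[A particle in a Bose gas beyond the Bogoliubov limit]{Scattering for a particle in a Bose gas beyond the Bogoliubov limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of a particle weakly coupled to a Bose gas that obeys the full nonlinear Gross--Pitaevskii equation. In dimension three, a subsonic particle becomes ballistic and the field splits into a traveling wave and a free wave. In dimension five and higher this holds for every initial velocity, and the limiting speed is at most the speed of sound.
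\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and results obtained}
J. Fr\"ohlich, Z. Gang and A. Soffer \cite{FGS1,FGS2} proposed mean-field equations for a heavy particle in a dense Bose gas. When the atoms interact through a contact potential, they read
\begin{equation*}
\begin{cases}
\dot X=P,\qquad \dot P=g\displaystyle\int \nabla_x W(x-X)\big(|\alpha|^2-\rho_0/g^2\big)\,dx,\\[2mm]
i\partial_t\alpha=\big(-\Delta+gW(x-X)\big)\alpha+\kappa_0\big(|\alpha|^2-\rho_0/g^2\big)\alpha .
\end{cases}
\end{equation*}
Here $X,P\in\R^d$ are the position and velocity of the particle, and $\alpha$ is the wave function of the gas. We normalize $2\kappa_0\rho_0/g^2=1$ and set $1+u=g\alpha/\sqrt{\rho_0}$, $M=g^2/(2\rho_0)$. This gives
\begin{equation}\label{sys}
\begin{cases}
\dot X=P,\qquad M\dot P=\displaystyle\int n\,\nabla V\,dx,\\[2mm]
i\partial_t u=-\Delta u+(n+V)(1+u),
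\end{cases}
\qquad
\begin{aligned}
n&=n(u)=\Re u+\tfrac12|u|^2,\\ V&=gW(x-X(t)).
\end{aligned}
\end{equation}
Thus $1+u$ solves the Gross--Pitaevskii equation in a potential carried by a particle of mass $M$. The Hamiltonian is
\[
\mathcal H=\frac M2|P|^2+E(u),\qquad E(u)=\int \frac12|\nabla u|^2+\frac12n^2+Vn\,dx .
\]
Small waves have dispersion relation $\omega(\xi)=|\xi|\sqrt{1+|\xi|^2}$, so the speed of sound is $1$. One expects a subsonic particle to move without friction, and a supersonic one to be slowed by Cherenkov radiation.

This picture has been confirmed in the Bogoliubov limit ($g\to0$ with $\rho_0$ fixed), where the field equation becomes linear. In dimension three, subsonic motion was treated by Egli, Fr\"ohlich, Gang, Shao and Sigal \cite{EFGSS} and by Fr\"ohlich and Gang \cite{FG1}. The latter authors proved in \cite{FG2} that a particle with initial speed in $[1.1,10]$ slows to the speed of sound. T. L\'eger \cite{Le} allowed every initial velocity in dimension five. Both supersonic results assume weak coupling and a potential whose Fourier transform vanishes at the origin. The ideal gas is studied in \cite{FGS2,EG}, and a related linear Schr\"odinger model in \cite{KK}.

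The full system, called the G-model in \cite{FG2}, is left open in \cite{FG2} and in \cite{Le}. Without the particle, small solutions scatter by the work of Gustafson, Nakanishi and Tsai \cite{GNT1,GNT2} and of Guo, Hani and Nakanishi \cite{GHN}. For obstacles with a prescribed velocity, see \cite{LW} on steady flows and \cite{AC} on dimension one. We know of no earlier result giving the asymptotic state of the coupled system \eqref{sys}. Here is an informal version of what we prove; the precise statements are Theorems \ref{thm3} and \ref{thm5}.

\begin{theorem}
Let the coupling and the initial field be small. Assume either that $d=3$ and $|P(0)|<1$, or that $d\geq5$, $\int W\neq0$ and $P(0)$ is arbitrary. Then the solution of \eqref{sys} is global, $P(t)\to P_\infty$ with $|P_\infty|\le1$, and
\[
u(t)=\Psi_{P_\infty}(\cdot-X(t))+\text{a free wave}+o(1)
\]
in the energy space, where $\Psi_{P_\infty}$ is a traveling wave of \eqref{sys}. The speed $|P_\infty|$ is close to $\min(|P(0)|,1)$.
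\end{theorem}

\subsection{Difficulties of the problem}
The proofs in \cite{FG2,Le} solve the field equation explicitly and obtain a closed equation for the particle. This is impossible for \eqref{sys}. Moreover, a supersonic particle hands a fixed fraction of its energy to the field, and for a heavy particle this energy is not small. Its speed then approaches the threshold $1$, beyond which there is no traveling wave to modulate around.

In dimension three the nonlinearity itself is an obstacle. Quadratic terms sit exactly at the Strauss exponent \cite{St}, where dispersive estimates fail to close by a logarithm. The vector fields used in \cite{GNT2,GHN} commute badly with a potential located at distance $t$ from the origin.

\subsection{The role of the space dimension}
Our passage through the speed of sound uses that $v\mapsto\Psi_v$ is Lipschitz in the energy space up to $|v|=1$. The integral that controls this converges exactly when $d\ge5$ (Lemma \ref{mult}). \emph{We do not obtain the supersonic case in dimension three}, and we do not treat $d=4$.

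\subsection{Strategy of the proof}
\subsubsection*{Step 1: Reformulation}
We apply the normal form of \cite{GNT1,GNT2}. For supersonic $v$ we build profiles $\Psi_v$ that are exact traveling waves once a correction $e_v$, supported in frequency near the Cherenkov surface, is added to the potential. The parameter $v(t)$ is fixed by a symplectic orthogonality condition, as in \cite{SW,BP,IKV}.

\subsubsection*{Step 2: Friction when $d\geq5$}
The squared dual Strichartz norm of $e_v$ has size $g^2(|v|-1)^{d-1}$. This is also the size of the Cherenkov drag \cite{AP,FG2}. We show that the time integral of this quantity is bounded by the radiated energy, hence by conservation of $\mathcal H$. No equation for $|P|$ is needed. The idea of exploiting the finiteness of the radiated energy goes back to Komech, Kunze and Spohn \cite{KKS}.

\subsubsection*{Step 3: The quadratic term when $d=3$}
We sort the radiation by the dyadic time at which it was emitted. Recently emitted waves are small. Old waves are outgoing, so two of them meet only if their frequencies nearly coincide, and such an interaction is either nonresonant or has a very low output frequency. This is a form of the space-time resonance method \cite{GMS,GNT2}, with dyadic localization in the spirit of \cite{IP}. Since only a logarithm is missing, a tiny power gain suffices, and we need only crude weighted bounds.

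\subsection{Notations and main results}
\begin{itemize}
\item $L=\omega(D)$, $U=|\nabla|\la\nabla\ra^{-1}$, $B=\frac12(1-\Delta)^{-1}$ and $\cR=\nabla|\nabla|^{-1}\la\nabla\ra^{-1}$.
\item $\la f,h\ra=\Re\int \bar fh$ and $\cI[F](t)=\int_0^te^{-i(t-\tau)L}F(\tau)\,d\tau$.
\item $p=\frac{2d}{d-2}$, $p'=\frac{2d}{d+2}$, and $\frac1{a^*}=\frac1a-\frac1d$.
\item $\Delta_k$, $k\in2^{\mathbb Z}$, are Littlewood--Paley projections, and $\|f\|_{\cB^j}=\sup_k\la k\ra^j\|\Delta_kf\|_1$.
\item For $u=u_1+iu_2$ we put $u^\sharp=u_1+iUu_2$ and, for $1<a<\infty$,
\[
\|u\|_{j,a}=\|u^\sharp\|_{W^{j,a}}\simeq\|u_1\|_{W^{j,a}}+\|\nabla u_2\|_{W^{j-1,a}} .
\]
The space $\mathcal E^j$ consists of the $u\in L^p$ with $\|u\|_{j,2}<\infty$, and $\mathcal E^1$ is the energy space. Sobolev's inequality gives $\|u\|_{W^{j-1,a^*}}\lesssim\|u\|_{j,a}$ for $a<d$. The linearized field equation is $i\partial_tu^\sharp=Lu^\sharp$.
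\item $W$ is a real Schwartz function, $g,M>0$, and the data are $X(0)=0$, $P(0)=P_0$, $u(0)=u_0$.
\item Implicit constants depend on $d$, $W$ and the numbers $\gamma$, $R$ below. They depend on the bootstrap constant $K$ only when we write $\lesssim_K$.
\end{itemize}
The traveling waves $\Psi_v$ are constructed in Proposition \ref{tw}. We say that a global solution \emph{scatters in $\mathcal E^s$} if there are $P_\infty$, with $|P_\infty|\leq 1$, and $z_+\in H^s$ such that, as $t\to\infty$,
\begin{gather*}
P(t)\to P_\infty,\qquad \|u(t)-\Psi_{P_\infty}(\cdot-X(t))\|_\infty\to0,\\
\big\|\big(u(t)-\Psi_{P_\infty}(\cdot-X(t))\big)^\sharp-e^{-itL}z_+\big\|_{H^s}\to0 .
\end{gather*}

\begin{theorem}\label{thm3}
Let $d=3$. There is an absolute integer $N$ with the following property. For every $W$ and $\gamma\in(0,1)$ there are $\eps_0,C>0$ such that, if $\eps\le\eps_0$ and
\[
|P_0|\le1-\gamma,\qquad g^2+\|\la x\ra^2u_0\|_{H^N}^2\le\eps\min(1,M),
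\]
then the solution of \eqref{sys} is global and scatters in $\mathcal E^2$. Moreover $|P(t)-P_0|\le C\eps$ for all $t\geq0$.
\end{theorem}

\begin{theorem}\label{thm5}
Let $d\ge5$, $\int W\ne0$ and $R\ge1$. There are $\eps_0,C>0$ such that, if $\eps\le\eps_0$, $u_0\in\mathcal E^d$ and
\[
M\le R,\qquad|P_0|\le R,\qquad g^2+\|u_0\|_{d,2}^2\le\eps M,
\]
then the solution of \eqref{sys} is global and scatters in $\mathcal E^d$. Moreover
\begin{equation}\label{speed}
\big||P_\infty|-\min(|P_0|,1)\big|\le C\sqrt\eps,\qquad\int_0^\infty(|P(t)|-1)_+^{d-1}\,dt\le C\frac M{g^2}.
\end{equation}
\end{theorem}

\begin{remark}
Since $g^2/M=2\rho_0$, both theorems are uniform as $g\to0$ with $\rho_0$ small and fixed. They also cover any fixed mass $M$. No symmetry or Wiener condition is imposed on $W$. The generic condition $\int W\neq0$ is the one excluded in \cite{FG2,Le}. The data in Theorem \ref{thm5} carry no weights; correspondingly, we do not claim the pointwise rates or the exact equality $|P_\infty|=1$ obtained in \cite{FG2} for the linear model.
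\end{remark}

\section{Set-up}

\subsection{Preliminaries}
The nonlinear part of the field equation is $\frac12|u|^2+nu+V(1+u)$. For $d\geq5$ it is Lipschitz from bounded sets of $\mathcal E^d$ to $H^d$, because $\mathcal E^d\subset L^p\cap L^\infty\subset L^4$. For $d=3$ it is Lipschitz on bounded sets of $H^N$. By contraction, \eqref{sys} has a unique solution, which persists as long as its norm stays bounded. Conservation of $\mathcal H$ gives, under the hypotheses of either theorem,
\begin{equation}\label{energy}
\tfrac M2|P|^2+\tfrac12\|\nabla u\|_2^2+\tfrac14\|n\|_2^2\le\tfrac M2|P_0|^2+C\eps M .
\end{equation}

\subsection{The normal form}
Following \cite{GNT2}, let $m=u_1+B|u|^2$ and $z=Z(u)=m+iUu_2$. Define
\[
G=(n+V)u_1,\qquad J=2u_1\nabla u_2+\nabla\big((\tfrac12|u|^2+V)u_2\big),\qquad\cN(u,V)=G-i\cR\cdot J .
\]

\begin{lemma}
For any real potential $V$, the field equation implies
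\begin{equation}\label{mu2}
\partial_tu_2=-(1-\Delta)m-V-G,\qquad\partial_tm=-\Delta u_2-(1-\Delta)^{-1}\nabla\cdot J,
\end{equation}
that is, $i\partial_tz=Lz+UV+U\cN(u,V)$. Moreover
\begin{equation}\label{zn}
z=n+(1-\Delta)^{-1}\nabla\cdot\Re(\bar u\nabla u)-i\cR\cdot\nabla u_2 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial_tu_1=-\Delta u_2+(n+V)u_2$ and $\partial_tu_2=\Delta u_1-(n+V)(1+u_1)$. The identity $(1-\Delta)m=n-\Delta u_1$ gives the first equation. Next,
\[
\tfrac12\partial_t|u|^2=-\nabla\cdot(u_1\nabla u_2-u_2\nabla u_1)-(n+V)u_2,
\]
and $\nabla(u_1u_2)+u_1\nabla u_2-u_2\nabla u_1=2u_1\nabla u_2$, which gives the second. Finally $m=n-\frac12U^2|u|^2$ and $U=-\cR\cdot\nabla$.
\end{proof}

\subsection{Traveling waves}
Let $\mathbb V$ be the closed ball of radius $R+2$ if $d\ge5$, and of radius $1-\gamma/2$ if $d=3$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $v\in\mathbb V$ set
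\[
\kappa_v=(|v|^2-1)_+^{1/2},\quad D_v(\xi)=1+|\xi|^2-\frac{(v\cdot\xi)^2}{|\xi|^2},\quad b_v=\chi\Big(\frac{D_v}{\kappa_v^2}\Big),\quad\sigma_v=\frac{1-b_v}{D_v},
\]
with $b_v=0$ when $|v|\le1$. Note that $b_v=1$ near the Cherenkov surface $\{\omega(\xi)=v\cdot\xi,\ \xi\neq0\}$. Let $\ell=3d$ if $d\geq5$, and $\ell=N+10$ if $d=3$.

\begin{proposition}\label{tw}
For $g$ small and $v\in\mathbb V$ there are $\Psi_v\in H^\ell$ and a real $e_v$ with
\begin{equation}\label{tweq}
iv\cdot\nabla\Psi_v-\Delta\Psi_v+\big(n(\Psi_v)+gW+e_v\big)(1+\Psi_v)=0 .
\end{equation}
With $z_v=Z(\Psi_v)$, they satisfy:
\begin{enumerate}
\item[(a)] $\|\Psi_v\|_{H^\ell}+\|\Psi_v\|_{\ell-1,p'}+\|z_v\|_{W^{\ell-1,p'}}\lesssim g$ and $\|\Psi_v-\Psi_{v'}\|_{\ell,2}+\|z_v-z_{v'}\|_{H^\ell}\lesssim g|v-v'|$.
\item[(b)] $e_v=-b_v(D)(gW+S_v')$ with $\|S'_v\|_{\cB^0}\lesssim g^2$. In particular $e_v=0$ if $|v|\le1$.
\item[(c)] If $d=3$, then $\|\la x\ra z_v\|_2+\|z_v\|_{\cB^\ell}\lesssim g$ and $\|z_v-z_{v'}\|_{\cB^\ell}\lesssim g|v-v'|$. Also $\|z_v\|_{W^{\ell-1,a}}+\|\Psi_v\|_{\ell-1,a}\lesssim_ag$ for $1<a\le2$.
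\end{enumerate}
\end{proposition}
\begin{proof}
We reduce to a convolution equation, as in \cite{Gr}. In \eqref{mu2} replace $\partial_t$ by $-v\cdot\nabla$ and $V$ by $\tilde V=gW+e$. Eliminating $u_2$ yields
\[
D_v\hat m+\hat e+\hat S=0,\qquad\hat S=g\hat W+\hat G+\frac{(v\cdot\xi)(\xi\cdot\hat J)}{|\xi|^2\la\xi\ra^2}.
\]
We therefore seek a fixed point of the map $(u,e)\mapsto(u',e')$ given by $m=-\sigma_v(D)S$ and
\[
e'=-b_v(D)S,\qquad u_1'=m-B|u|^2,\qquad u_2'=\Delta^{-1}\big(v\cdot\nabla m-(1-\Delta)^{-1}\nabla\cdot J\big).
\]
A small fixed point solves \eqref{tweq}. Indeed, call $if$ the left side of \eqref{tweq}. By the computation that led to \eqref{mu2}, the two equations say that $f_2=0$ and $f_1+2B(u_1f_1+u_2f_2)=0$. Since $f_1\in L^2$ and $\|u\|_\infty$ is small, $f=0$.

\emph{The case $d\geq5$.} Take $u\in\mathcal E^\ell$, and $e\in L^{p'}$ with Fourier support in a fixed ball containing the supports of all $b_v$. The products $u_iu_j$ lie in $H^\ell$. Hence each term of $G$ is a product of two functions in $H^\ell$, and each term of $J$ is a product of two functions in $H^{\ell-1}$. The one exception is $u_2\nabla\tilde V$, where we use $u_2\in W^{\ell-1,p}$ and $\nabla\tilde V\in W^{\ell-1,p'}$. So on the ball of radius $Cg$,
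\begin{equation}\label{GJ}
\|G\|_{W^{\ell,1}\cap H^\ell}+\|J\|_{W^{\ell-1,1}\cap H^{\ell-1}}+\|S-gW\|_{\cB^\ell\cap H^\ell}\lesssim g^2,
\end{equation}
and these maps have Lipschitz constant $O(g)$. By Lemma \ref{mult}(ii), our map is a contraction of this ball and is $O(g)$-Lipschitz in $v$. This gives the fixed point, its Lipschitz dependence on $v$, and (b). The same lemma bounds $m$ in $W^{\ell,p'}$. The formulas for $u'$ then bound $u_1$ and $\nabla u_2$ in $W^{\ell-1,p'}$, and $u_2\in L^2$ by Sobolev's inequality.

\emph{The case $d=3$.} Now $e=0$, and $\sigma_v$, $\partial_v\sigma_v$ are Mikhlin symbols of order $-2$. We use the norm $\|u\|_{H^\ell}+\|\la x\ra(u_1,\nabla u)\|_2$, for which \eqref{GJ} still holds. We have $u_2'\in L^2$ because $\hat m,\hat J$ are bounded and $|\xi|^{-1}\in L^2_{\rm loc}$. Mikhlin multipliers are bounded on $\la x\ra^{-1}L^2$, by Hardy's inequality in $\xi$. The weighted norms of $G$, $J$ and $|u|^2$ are $O(g^2)$, using $\|\la x\ra|u|^2\|_2\le\|\la x\ra u\|_6\|u\|_3$. So the map is again a contraction, Lipschitz in $v$. Mikhlin multipliers are also bounded on $\cB^\ell$, which gives the bounds on $z_v$ in that space. The $L^a$ bounds follow from Bernstein's inequality at low frequency, interpolation with $H^\ell$ at high frequency, and $\Psi_v^\sharp=z_v-B|\Psi_v|^2$.
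\end{proof}

Let $E'(u)=-\Delta u+(n+V)(1+u)$. The force on the particle equals $-\la E'(u),\nabla u\ra$. If $|v|\le1$ and $u=\Psi_v$, it is $\la iv\cdot\nabla\Psi_v,\nabla\Psi_v\ra=0$. So in that case $X=vt$, $u=\Psi_v(\cdot-vt)$ is an exact solution of \eqref{sys}.

\subsection{Modulation}
Given a function $v(t)$, we write $\kappa=\kappa_{v(t)}$. We denote by $\Psi$, $e$, $z_v$ the profiles of parameter $v(t)$ centered at $X(t)$, and by $\dot z_v$ the time derivative through $v(t)$ alone. Put
\begin{equation}\label{rw}
r=u-\Psi,\qquad\zeta=Z(u)-z_v=r^\sharp+w,\qquad w=B\big(2\Re(\bar\Psi r)+|r|^2\big).
\end{equation}
Subtracting the equations for $Z(u)$ and $z_v$ gives
\begin{equation}\label{zeta}
i\partial_t\zeta=L\zeta-Ue+U\big[\cN(u,V)-\cN(\Psi,V+e)\big]+i(P-v)\cdot\nabla z_v-i\dot z_v .
\end{equation}
We choose $v(t)$ by the condition
\begin{equation}\label{orth}
M(v-P)=\Omega(\Psi,r),\qquad\Omega(f,h):=\int f_1\nabla h_2+h_1\nabla f_2\,dx .
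\end{equation}
Let $\varrho=\|r\|_{1,p}+\|U^{-1/p}\zeta\|_p$ if $d\ge5$, and $\varrho=\|r\|_{W^{1,6}}$ if $d=3$.

\begin{lemma}\label{mod}
Suppose that on $[0,t^*]$ we have $\|u\|_{1,2}\le K'\sqrt M$ and $\|u\|_{L^d\cap L^\infty}\le1$. Suppose also that $|P|\le R+1$ if $d\geq5$, and $|P|\le1-3\gamma/4$ if $d=3$. If $\eps$ is small in terms of $K'$, then \eqref{orth} has a unique solution $v(t)\in\mathbb V$. It is Lipschitz in $t$, and
\begin{equation}\label{modest}
M|P-v|\lesssim g\min(\|r\|_{1,2},\|r\|_{1,p}),\qquad M|\dot v|\lesssim(g+\eps)\varrho^2+g\kappa^{d-1}\varrho .
\end{equation}
\end{lemma}
\begin{proof}
We work in the frame of the particle. By Proposition \ref{tw}(a), the map $v\mapsto M^{-1}\Omega(\Psi_v,u-\Psi_v)$ has size and Lipschitz constant $O\big(g(K'\sqrt M+g)/M\big)$, which is $O_{K'}(\sqrt\eps)$. This gives existence, uniqueness and Lipschitz continuity. The first estimate is H\"older's inequality.

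In this frame $i\partial_tu=iP\cdot\nabla u+E'(u)$ and $\Omega(\Psi,\partial_tu)=\la\nabla\Psi,i\partial_tu\ra$. Moreover $\la\nabla\Psi,iP\cdot\nabla\Psi\ra=0$, and \eqref{tweq} gives
\[
\la\nabla\Psi,iv\cdot\nabla r\ra=-\la iv\cdot\nabla\Psi,\nabla r\ra=\la E'(\Psi)+e(1+\Psi),\nabla r\ra .
\]
Differentiating \eqref{orth} and using $M\dot P=-\la E'(u),\nabla u\ra$, we obtain
\begin{align*}
M\dot v={}&\Omega(\partial_t\Psi,r-\Psi)+\la\nabla\Psi,i(P-v)\cdot\nabla r\ra\\
&-\la E'(u)-E'(\Psi),\nabla r\ra+\la e(1+\Psi),\nabla r\ra .
\end{align*}
The first term is $O_{K'}(\sqrt\eps M|\dot v|)$ and is absorbed. The second is $O(g|P-v|\varrho)=O(\eps\varrho^2)$.

For the third, let $\Phi(u)=\frac12n^2+Vn$. The gradient of $\Phi(u)-\Phi(\Psi)-\Phi'(\Psi)r$ integrates to zero, so this term equals
\[
\int\tfrac12|r|^2\nabla V+\big\la\tfrac12|r|^2(1+u)+\Re\big((1+\bar\Psi)r\big)r,\nabla\Psi\big\ra .
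\]
After integrating $\frac12|r|^2\nabla(V+\Psi_1)$ by parts, it is bounded by a constant times
\[
\int(|V|+|\Psi_1|+|\nabla\Psi|)\,|r|\,(|r_1|+|\nabla r|)+\int(|\Psi|+|r|)\,|\nabla\Psi|\,|r|^2\lesssim g\varrho^2 .
\]
For $d\ge5$ we used the H\"older exponents $(d/3,p^*,p)$ and $(d,d/3,p^*,p^*)$. For $d=3$ we used $(3/2,6,6)$ and $(\infty,3/2,6,6)$.

The last term is present only for $d\ge5$. Since $r_1=\Re\zeta-w$, it is at most a constant times
\[
\|U^{1/p}\nabla e\|_{p'}\|U^{-1/p}\zeta\|_p+\|e\|_2\|\nabla w\|_2+\|e\|_d\|\Psi\|_2\|\nabla r\|_p .
\]
Here $\|\nabla w\|_2\lesssim(\|\Psi\|_d+\|r\|_d)\|\nabla r\|_p+\|\nabla\Psi\|_{d/2}\|r\|_{p^*}\lesssim\varrho$. By \eqref{bv}, the sum is $O(g\kappa^{d-1}\varrho)$.
\end{proof}

\section{Ballistic motion in dimension five and higher}\label{sec5}

\subsection{The bootstrap}
Let $j_*=\lfloor d/2\rfloor+1$ and $\|r\|_*=\|r\|_{j_*,d/2}$. Then $H^d\subset W^{j_*,d/2}$ and $\|r\|_{W^{j_*-1,d}}+\|r\|_\infty\lesssim\|r\|_*$. On $[0,t^*]$ define
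\[
\|\zeta\|_{\rm St}=\|\zeta\|_{L^\infty H^d}+\|U^{-1/p}\zeta\|_{L^2W^{d,p}},\qquad A^2=g^2\int_0^{t^*}\kappa^{2d-2}\,dt .
\]
For a large constant $K$ we make the bootstrap assumptions
\begin{equation}\label{boot5}
\|\zeta\|_{\rm St}\le K\sqrt M,\qquad\sup_{[0,t^*]}\|r\|_*\le\eps^{1/20}.
\end{equation}
They hold for small $t^*$. By \eqref{energy} and the next lemma they imply the hypotheses of Lemma \ref{mod}, so the solution and $v$ extend past $t^*$. It remains to improve them.

\subsection{Easier terms}
\begin{lemma}\label{nl5}
If $\|r\|_*\le1$, then for $(j,a)\in\{(d,2),(d,p),(j_*,d/2)\}$,
\begin{gather*}
\|w\|_{W^{j,a}}\lesssim(g+\|r\|_*)\|r\|_{j,a},\\
\|\cN(u,V)-\cN(\Psi,V)\|_{W^{d,p'}}\lesssim(g+\|r\|_*)\|r\|_{d,p}.
\end{gather*}
\end{lemma}
\begin{proof}
Expand by Leibniz's rule; note that $B$ gains two derivatives and $\cR$ gains one. In each product select a factor $f$ of highest order among those coming from $r$, preferring $r_1$ to $r_2$. Any other factor coming from $r$ has order at most $j_*-1$. So every other factor is $O(g+\|r\|_*)$ in $L^d$, and also in $L^{d/2}$ unless it is an undifferentiated $r_2$.

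For $w$, put $f$ in $L^{a^*}$ and the other factor in $L^d$. For $\cN$, suppose first that $f$ is not an undifferentiated $r_2$. Then use the exponents $(p,d/2)$ for bilinear terms and $(p,d,d)$ for trilinear ones. This is allowed because $u_1^2$ and $u_1\nabla u_2$ contain no undifferentiated $u_2$.

Now suppose that $f=r_2$. A bilinear term is then $r_2\partial^\alpha V$, and we use $(p^*,d/3)$. Each trilinear term contains $u_1$ or a derivative, which must now belong to $\Psi$, and we use $(p^*,d/2,d)$.
\end{proof}

Under \eqref{boot5} we thus have $\|r\|_{j,a}\simeq\|\zeta\|_{W^{j,a}}$ for these pairs. In particular $\varrho\lesssim\tilde\varrho:=\|U^{-1/p}\zeta\|_{W^{d,p}}$. Split $\zeta=\zeta_0+\zeta'$, where
\[
\zeta_0=-ig\,\cI\big[Ub_{v}(D)W(\cdot-X)\big].
\]
By \eqref{zeta} and Proposition \ref{tw}(b), $i\partial_t\zeta'=L\zeta'+F-i\dot z_v$, where
\begin{equation}\label{F}
\|U^{1/p}F\|_{W^{d,p'}}\lesssim g^2\kappa^{d-1}+(g+\eps+\|r\|_*)\tilde\varrho,\qquad\|\dot z_v\|_{H^d}\lesssim g|\dot v| .
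\end{equation}
Here we used Lemma \ref{nl5}, \eqref{modest} and \eqref{bv}. We also used that $\cN(\Psi,V+e)-\cN(\Psi,V)=e\Psi_1+iU(e\Psi_2)$ is $O(\|e\|_{W^{d,d}}\|\Psi\|_{H^d})$ in $W^{d,p'}$.

\subsection{The friction estimate}
The Strichartz estimate and \eqref{bv} give
\begin{equation}\label{z0}
\|\zeta_0\|_{\rm St}\lesssim A .
\end{equation}
The next lemma reverses this inequality with only the final $L^2$ norm on the right. It is proved in Section \ref{secfr}.

\begin{lemma}\label{friction}
For every Lipschitz $v:[0,t^*]\to\mathbb V$ and every $C^1$ trajectory with $\dot X=P$,
\[
A^2\lesssim\|\zeta_0(t^*)\|_2^2+g^2\Big(1+\int_0^{t^*}|\dot v|\,dt+\int_0^{t^*}|P-v|^2\,dt\Big).
\]
\end{lemma}

\subsection{Conclusion of the bootstrap}
Recall that $g\le\sqrt{\eps M}$ and $M\le R$. From \eqref{modest} and \eqref{boot5},
\begin{equation}\label{var}
\|P-v\|_{L^2}\lesssim_K\sqrt\eps,\qquad\int_0^{t^*}|\dot v|\,dt\lesssim_K\sqrt\eps+\frac A{\sqrt M}.
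\end{equation}
Since $\|\zeta(0)\|_{H^d}\lesssim\sqrt{\eps M}$, the Strichartz estimate and \eqref{F} give
\[
\|\zeta'\|_{\rm St}\lesssim_K\eps^{1/20}(\sqrt M+A).
\]
On the other hand, \eqref{energy} and \eqref{zn} give $\|\zeta(t^*)\|_2\lesssim\sqrt M$, with a constant independent of $K$. Lemma \ref{friction} now yields
\[
A^2\le CM+C_K\eps^{1/10}(M+A^2).
\]
For $\eps$ small we get $A\lesssim\sqrt M$, and then $\|\zeta\|_{\rm St}\lesssim\sqrt M$ by \eqref{z0}. Fixing $K$ large improves the first bound in \eqref{boot5}.

For the second bound, Lemma \ref{disp} and \eqref{bk} give $\|e^{-itL}Ub_v(D)W\|_{W^{j_*,\infty}}\lesssim\la t\ra^{-d/2}$. Hence $\|\zeta_0(t)\|_{W^{j_*,\infty}}\lesssim g$. Interpolation with \eqref{z0} gives $\|\zeta_0(t)\|_{W^{j_*,d/2}}\lesssim g^{1-4/d}\lesssim\eps^{1/10}$. Applying the Strichartz estimate to $\zeta'$ on $[0,t]$, we find
\[
\|r(t)\|_*^2\lesssim\eps^{1/5}+\|\zeta'(t)\|_{H^d}^2\lesssim_K\eps^{1/5}+\int_0^t\|r\|_*^2\,\tilde\varrho^2\,d\tau .
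\]
As $\int\tilde\varrho^2\le K^2R$, Gr\"onwall's lemma gives $\|r\|_*\lesssim_K\eps^{1/10}$. This closes the bootstrap, and all the bounds above hold on $[0,\infty)$.

By \eqref{var}, $v(t)$ has a limit $P_\infty$. Since $A<\infty$, we have $|P_\infty|\le1$. The function $\min(|v|,1)$ varies only on the set where $\kappa=0$, and \eqref{modest} gives
\[
\int_{\{\kappa=0\}}|\dot v|\,dt\lesssim g+\eps\lesssim\sqrt\eps .
\]
As $|v(0)-P_0|\lesssim\eps$, this proves the first part of \eqref{speed}. The second follows from $(|P|-1)_+\le\kappa^2+|P-v|$, $A^2\lesssim M$ and \eqref{var}.

\section{Proof of Lemma \ref{friction}}\label{secfr}

\subsection{The frozen kernel}
By Plancherel's theorem, $\|\zeta_0(t^*)\|_2^2=(2\pi)^{-d}g^2\int_0^{t^*}\!\int_0^{t^*}\cK\,d\tau\,dt$, where
\[
\cK(t,\tau)=\int U^2b_{v(t)}b_{v(\tau)}|\hat W|^2e^{i(t-\tau)\omega-i(X(t)-X(\tau))\cdot\xi}\,d\xi .
\]
We compare it with the kernel of uniform motion,
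\[
\cK_0(t,\tau)=\int U^2b_{v(t)}^2|\hat W|^2e^{i(t-\tau)(\omega-v(t)\cdot\xi)}\,d\xi .
\]
Fix $t$ with $\kappa=\kappa_{v(t)}>0$. The support of $b_{v(t)}$ lies in $\{|\xi|\lesssim\kappa\}$ and has measure $O(\kappa^{2d-1})$, so both kernels are $O(\kappa^{2d+1})$. By Lemma \ref{disp} and \eqref{bk} with $a=1$, they are also $O\big(|t-\tau|^{-d/2}\sum_{k\lesssim\kappa}k^{2+(d-2)/2}\big)$. Thus, whatever the value of $v(\tau)$,
\begin{equation}\label{Kb}
|\cK|+|\cK_0|\lesssim\kappa^{2d+1}\la\kappa^3(t-\tau)\ra^{-d/2}.
\end{equation}

It follows that the image of the measure $U^2b_v^2|\hat W|^2d\xi$ under $\xi\mapsto\omega-v\cdot\xi$ has a continuous density $f$, and $\int_\R\cK_0\,d\tau=2\pi f(0)$. Use polar coordinates with $\rho=|\xi|$ and $\theta$ the angle to $v$. Then $\omega-v\cdot\xi=\rho(\la\rho\ra-|v|\cos\theta)$. Where this vanishes, $b_v=1$ and $|v|^2\sin^2\theta=\kappa^2-\rho^2$. Since $\hat W(0)\ne0$, we can fix a small $c$ such that $|\hat W|\gtrsim1$ for $\rho\le2c\kappa$. Integrating first in $\cos\theta$,
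\begin{equation}\label{K0}
\int_\R\cK_0\,d\tau\gtrsim\int_{c\kappa}^{2c\kappa}\rho^2\,\frac{\rho^{d-1}(\kappa^2-\rho^2)^{(d-3)/2}}{\rho}\,d\rho\gtrsim\kappa^{2d-2}.
\end{equation}

\subsection{Good and bad times}
Let $\Lambda$ be large and $\eta$ small, and put $J_t=\{\tau:|\tau-t|\le\Lambda\kappa^{-3}\}$. Call $t$ \emph{good} if
\[
J_t\subset[0,t^*],\qquad\int_{J_t}|\dot v|\le\eta\kappa^2,\qquad\int_{J_t}|P-v|^2\le\eta^2\kappa .
\]
For $t$ good and $\tau\in J_t$ we have
\[
|X(t)-X(\tau)-(t-\tau)v(t)|\lesssim\Lambda\eta\kappa^{-1},\qquad|b_{v(\tau)}-b_{v(t)}|\lesssim\eta,
\]
the latter because $|\partial_vb_v|\lesssim\kappa_v^{-2}$. Hence $|\cK-\cK_0|\lesssim\Lambda\eta\kappa^{2d+1}$ on $J_t$. Using \eqref{Kb} outside $J_t$, together with \eqref{K0},
\[
\Re\int_0^{t^*}\cK\,d\tau\ge\big(c_0-C\Lambda^{1-d/2}-C\Lambda^2\eta\big)\kappa^{2d-2}\ge\tfrac12c_0\kappa^{2d-2},
\]
once $\Lambda$ and then $\eta$ are fixed suitably. For the other times with $\kappa>0$, which we call bad, \eqref{Kb} gives $\int|\cK|\,d\tau\lesssim\kappa^{2d-2}$. So it remains to bound the integral of $\kappa^{2d-2}$ over bad times.

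Let $\lambda\lesssim1$ be dyadic. By Fubini's theorem and Chebyshev's inequality, the bad times with $\lambda\le\kappa<2\lambda$ have measure
\[
\lesssim\lambda^{-3}\Big(1+\lambda^{-2}\int|\dot v|+\lambda^{-1}\int|P-v|^2\Big).
\]
Multiply by $\lambda^{2d-2}$ and sum over $\lambda$. The sum converges since $2d-7>0$. \qed

\section{Ballistic motion in dimension three}\label{sec3}

\subsection{The bootstrap}
Here $e=0$. We write $|f|_a=\|f\|_{W^{2,a}}$ and $\beta=g+\|\la x\ra^2u_0\|_{H^N}$, so that $\beta^2\le2\eps\min(1,M)$. A small absolute constant $\nu\le1/400$ is fixed in Section \ref{secq}. We set $\delta=\nu/12$ and take $N\ge3+2/\nu$.

Our unknown is $y=U^{-1}\zeta$, so that $r_1=U\Re y-w$ and $r_2=\Im y$. By \eqref{zeta},
\[
i\partial_ty=Ly+\cQ(y,y)+\mathcal C+\mathcal M,
\]
where $\mathcal M=-iU^{-1}\dot z_v$ and
\begin{align*}
\cQ(f,h)&=(U\Re f)(U\Re h)-2i\cR\cdot(U\Re f\,\nabla\Im h),\\
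\mathcal C&=\cN(u,V)-\cN(\Psi,V)-\cQ(y,y)+i(P-v)\cdot\nabla U^{-1}z_v .
\end{align*}
H\"older's inequality gives
\begin{equation}\label{Qb}
|\cQ(f,h)|_a\lesssim|Uf|_q|Uh|_{\tilde q},\qquad\tfrac1a=\tfrac1q+\tfrac1{\tilde q},\quad1<a,q,\tilde q<\infty .
\end{equation}

Let $\|f\|_{\mathcal D}=\|f\|_{H^N}+\|Uf\|_{\cB^6}$. Proposition \ref{tw}(c) gives $\|y(0)\|_{\mathcal D}\lesssim\beta$ and $\|\mathcal M\|_{\mathcal D}\lesssim g|\dot v|$. If $\|f\|_{\mathcal D}\le1$, then $\|\Delta_kf\|_a\lesssim k^{2-3/a}$ for $k\le1$. Hence, by Lemma \ref{disp}, for $t\geq1$,
\begin{equation}\label{D}
|U^{1/12}f|_{3/2}\lesssim1,\qquad|e^{-itL}f|_6\lesssim t^{-1}+\sum_{k\le1}\min(k^{3/2},t^{-1}k^{-1/6})\lesssim t^{-9/10}.
\end{equation}

For $T\in\{1,2,4,\dots\}$ let $I_T=[T-1,2T-1)$ and $I_T^*=I_T\cap[0,t^*]$. Define, for all $t\ge0$,
\[
y_T=-i\,\cI\big[1_{I_T^*}(\cQ(y,y)+\mathcal C+\mathcal M)\big],
\]
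with $e^{-itL}y(0)$ added to $y_1$. Then $y=\sum_Ty_T$ on $[0,t^*]$. Let $[\phi]_T$ be the smallest constant $c$ such that, for all dyadic $T_1\ge T$,
\begin{equation}\label{norm}
\begin{gathered}
\|\phi\|_{L^\infty H^2}\le c\,T^{-1/4},\qquad\|\phi\|_{L^3(I_{T_1};W^{2,3})}\le c\,T_1^{-1/6}T^{-\delta},\\
\|\phi\|_{L^2(I_{T_1};W^{2,6})}\le c\,T_1^{-1/4}\big(T^{-\delta}+(T/T_1)^{1/4}\big).
\end{gathered}
\end{equation}
The bootstrap assumptions are
\begin{equation}\label{boot3}
\sup_T\,[y_T]_T\le K\beta,\qquad\sup_{[0,t^*]}\|u\|_{H^2}\le K^2\beta,\qquad\sup_{[0,t^*]}|P-P_0|\le\gamma/4 .
\end{equation}
They imply the hypotheses of Lemma \ref{mod}. Summing \eqref{norm} gives
\begin{equation}\label{sum}
\|y\|_{L^\infty H^2}+T^{1/6}\|y\|_{L^3(I_T^*;W^{2,3})}+T^{1/4}\|y\|_{L^2(I_T^*;W^{2,6})}\lesssim K\beta .
\end{equation}
Since $\|w\|_{W^{j,a}}\lesssim(g+\|r\|_\infty)\|r\|_{W^{j,a}}$, we have $\|r\|_{W^{j,a}}\lesssim\|y\|_{W^{j,a}}$ for $j\le N$ and $2\le a\le6$.

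\subsection{Linear estimates}
\begin{lemma}\label{lin}
Let $F$ be supported in $I_T$ and let $\tau\in\overline{I_T}$. Then
\begin{align}
[\cI F]_T&\lesssim T^{1/3+\delta}\|U^{1/12}F\|_{L^{3/2}W^{2,3/2}},\label{l1}\\
[\cI F]_T&\lesssim T^{1/4}\|F\|_{L^2(W^{2,12/11}\cap W^{2,3/2})},\label{l2}\\
[1_{t\ge\tau}e^{-i(t-\tau)L}f]_T&\lesssim T^{1/4+\delta}\big(\|f\|_{H^2}+|U^{1/12}f|_{3/2}\big).\label{l3}
\end{align}
\end{lemma}
\begin{proof}
Consider first \eqref{l1} and \eqref{l3}. The $L^\infty H^2$ bound and the bounds for $T_1\le2T$ follow from the Strichartz estimates. Indeed, H\"older's inequality in time costs $T^{1/12}$ to pass from $L^{3/2}$ to $L^{4/3}$, and again $T^{1/12}$ from $L^4$ to $L^3$. For $T_1\ge4T$ the time lag is comparable to $T_1$, and we use
\[
\|e^{-itL}f\|_3\lesssim t^{-1/2}\|U^{1/12}f\|_{3/2},\qquad\|e^{-itL}f\|_{L^2(t\simeq T_1;L^6)}\lesssim T_1^{-1/4}\|U^{1/12}f\|_{3/2}.
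\]
The second bound interpolates between the endpoint Strichartz estimate and the $L^{6/5}\to L^6$ decay. We conclude by Minkowski's inequality, at the cost of $T^{1/3}$ in \eqref{l1}.

For \eqref{l2}, normalize the norm of $F$ to $1$; then $F$ is also bounded in $L^2W^{2,6/5}$. The first and third bounds in \eqref{norm} follow from the endpoint Strichartz estimate and, for $T_1\ge4T$, from $|\cI F(t)|_6\lesssim T_1^{-1}T^{1/2}$.

For the second bound, let $\phi_\lambda$ be the part of $\cI F$ with time lag in $[\lambda,2\lambda)$, for dyadic $\lambda\ge1$. Let $h(t)$ be the norm of $F$ restricted to $(t-2\lambda,t-\lambda]$. Then
\[
|\phi_\lambda(t)|_2\lesssim h(t),\qquad|\phi_\lambda(t)|_{12}\lesssim\lambda^{-5/4}\min(\lambda,T)^{1/2}h(t),
\]
and so $|\phi_\lambda(t)|_3\lesssim\lambda^{-1/2}\min(\lambda,T)^{1/5}h(t)$. Since $\|h\|_\infty\le1$ and $\|h\|_2\lesssim\lambda^{1/2}$, we have $\|h\|_3\lesssim\lambda^{1/3}$. Therefore
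\[
\|\phi_\lambda\|_{L^3W^{2,3}}\lesssim\lambda^{-1/6}\min(\lambda,T)^{1/5}.
\]
Lags less than $1$ contribute $O(1)$, by the $L^{3/2}\to L^3$ decay and Young's inequality in time. On $I_{T_1}$ only $\lambda\simeq T_1$ occurs if $T_1\ge4T$, and only lags $O(T)$ occur otherwise. The total is $O(T_1^{-1/6}T^{1/5})$, which suffices since $\delta\le1/20$.
\end{proof}

\subsection{Easier terms}
\begin{lemma}\label{easy}
Assume \eqref{boot3}. For $j\in\{2,N\}$ and $\frac{12}{11}\le a\le\frac32$,
\[
\|\mathcal C\|_{W^{j,a}}\lesssim_K\sqrt\eps\,\|y\|_{W^{j,6}},\qquad\|\mathcal M\|_{L^1(I_T^*;\mathcal D)}\lesssim_K\eps\beta T^{-1/2},\qquad\int_0^{t^*}|\dot v|\lesssim_K\eps .
\]
\end{lemma}
\begin{proof}
Let $\frac1q=\frac1a-\frac16$, so that $q\in[\frac43,2]$. The last term of $\mathcal C$ is $O(g|P-v|)=O(\eps|y|_6)$. Substituting $r_1=U\Re y-w$ in the terms quadratic in $r$, we see that the rest of $\mathcal C$ consists of two kinds of terms, up to bounded multipliers.

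The first kind is a product of $r$ or $\nabla r$ with $V$, $\Psi_1$ or $\nabla\Psi_2$. These coefficients are $O(g)$ in $W^{N,q}$. The second kind is trilinear in $\Psi,r,y$, with at least one factor $r$ or $y$. By the Moser product inequality, we may put one factor $r$ or $y$ in $W^{j,6}$ and the other two in $W^{1,2q}\supset H^2$ (any number of derivatives may fall on $\Psi$). In both kinds, a factor $\nabla r$ always comes with the smoothing operator $\cR$. This proves the first bound.

By \eqref{modest} and \eqref{sum}, $\int_{I_T^*}|\dot v|\lesssim_KM^{-1}\beta^2T^{-1/2}$. The other two bounds follow, because $g\beta\le\beta^2\le2\eps M$.
\end{proof}

\begin{lemma}\label{aux}
Assume \eqref{boot3}. Then, for $t\le t^*$ and $T_1\geq4T$,
\begin{gather}
\|y\|_{L^\infty(I_T^*;H^N)}+\|y\|_{L^4(I_T^*;W^{N,3})}\lesssim_K\beta T,\label{a1}\\
\|\la x\ra\zeta(t)\|_2\lesssim_K\beta\la t\ra,\label{a2}\\
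\|y_T\|_{L^2(I_{T_1};W^{2,6})}\lesssim_K\beta\big((T/T_1)^{1/2}+T^{-1/2}T_1^{-2/5}\big).\label{a3}
\end{gather}
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the norm of $y$ in $L^\infty H^N\cap L^4W^{N,3}\cap L^2W^{N,6}$ on $I_T^*$. The Moser inequality and \eqref{sum} give
\[
\|\cQ(y,y)\|_{L^{4/3}W^{N,3/2}}\lesssim\|y\|_{L^2W^{2,3}}\,\mathcal S\lesssim_K\beta\mathcal S .
\]
By Lemma \ref{easy}, the Duhamel term on $I_T^*$ then has Strichartz norm $O_K(\sqrt\eps\,\mathcal S+\beta)$. Thus $\mathcal S\lesssim\|y(T-1)\|_{H^N}+C_K\beta$. Since $e^{-itL}$ is unitary, the $H^N$ norm of $y$ on $I_T^*$ is at most $\frac32\|y(T-1)\|_{H^N}+C_K\beta$. Iterating proves \eqref{a1}.

The density $\mathfrak e=\frac12|\nabla u|^2+\frac12n^2$ satisfies $\partial_t\mathfrak e=\nabla\cdot\Re(\partial_t\bar u\,\nabla u)-V\partial_tn$, and $\|\partial_tu\|_2\lesssim_K\beta$. Hence $\mathcal W=\int\la x-X\ra^2\mathfrak e$ satisfies $\dot{\mathcal W}\lesssim_K\beta\sqrt{\mathcal W}+\beta^2$, as one sees by first truncating the weight. So $\sqrt{\mathcal W}\lesssim_K\beta\la t\ra$. Now \eqref{a2} follows from \eqref{zn}, Proposition \ref{tw}(c), $|X|\le t$, and the boundedness of Mikhlin multipliers on $\la x\ra^{-1}L^2$.

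Finally, by \eqref{Qb} with exponents $(2,3)$, \eqref{sum} and Lemma \ref{easy}, $\cQ(y,y)+\mathcal C$ is $O_K(\beta T^{1/2})$ in $L^1(I_T^*;W^{2,6/5})$. The $L^{6/5}\to L^6$ decay gives the first term of \eqref{a3}. The second comes from \eqref{D}, applied to $\mathcal M$ and $y(0)$.
\end{proof}

\subsection{The quadratic term}
Inserting \eqref{sum} and \eqref{Qb} in \eqref{l1} loses a factor $T^\delta$. The following lemma, proved in Section \ref{secq}, recovers it.

\begin{lemma}\label{quad}
Assume \eqref{boot3}. Then $\big[\cI[1_{I_T^*}\cQ(y,y)]\big]_T\lesssim_K\beta^2$ for every $T$.
\end{lemma}

\subsection{Conclusion of the bootstrap}
We apply Lemma \ref{quad} to $\cQ$, estimate \eqref{l2} to $\mathcal C$, and estimates \eqref{l3} and \eqref{D} to $\mathcal M$ and $y(0)$. With Lemma \ref{easy} and \eqref{sum}, this gives
\[
[y_T]_T\le C\beta+C_K\sqrt\eps\,\beta .
\]
By \eqref{sum}, $\|u\|_{H^2}\lesssim K\beta$. By \eqref{modest} and Lemma \ref{easy}, $|P-P_0|\lesssim_K\eps$. So \eqref{boot3} improves if $K$ is large and then $\eps$ small. These assumptions hold at $t^*=0$, and the quantities in them are continuous in $t^*$ by Lemma \ref{lin}. In view of \eqref{a1}, the solution is global. By Lemma \ref{easy}, $v(t)$ has a limit $P_\infty\in\mathbb V$.

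\section{Proof of Lemma \ref{quad}}\label{secq}

We divide $y$ by $\beta$ and let constants depend on $K$. We may assume that $T$ is large and $I_T^*\neq\emptyset$. Set $\mu=T^{-\nu}$. Call $F$ \emph{acceptable} if
\[
\|U^{1/12}F\|_{L^{3/2}(I_T^*;W^{2,3/2})}\lesssim T^{-1/3-\delta}.
\]
By \eqref{l1}, acceptable terms can be discarded.

\subsection{Extreme frequencies}
Let $\Pi$ be a smooth frequency cutoff equal to $1$ for $\mu\le|\xi|\le\mu^{-1}$ and supported in $\mu/2\le|\xi|\le2\mu^{-1}$. By \eqref{sum} and \eqref{a1},
\[
\|U(1-\Pi)y\|_{L^3(I^*_T;W^{2,3})}\lesssim\mu T^{-1/6}+\mu^{N-2}T^{13/12}\lesssim\mu T^{-1/6}.
\]
By \eqref{Qb}, $\cQ(y,y)-\cQ(\Pi y,\Pi y)$ is acceptable.

\subsection{Recently emitted waves}
Write $y=y^{\rm old}+y^{\rm new}$ on $I_T^*$, where $y^{\rm old}=\sum_{T'\le T^{7/10}}y_{T'}$. By \eqref{norm},
\[
\|y^{\rm new}\|_{L^\infty H^2}\lesssim T^{-7/40},\qquad\|y^{\rm new}\|_{L^3(I_T^*;W^{2,3})}\lesssim T^{-1/6-7\delta/10}.
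\]
Consider a term of $\cQ(\Pi y,\Pi y)$ containing $y^{\rm new}$, and split its other factor according to the emission time $T'$.

The part with $T'>T^{1/3}$ is $O(T^{-1/6-\delta/3})$ in $L^3W^{2,3}$. Since $\frac7{10}+\frac13>1$, the product is acceptable.

The part with $T'\le T^{1/3}$ is $O(T^{-1/3})$ in $L^2W^{2,6}$ by \eqref{a3}, hence $O(T^{-1/6})$ in $L^{3/2}W^{2,6}$. Pairing it with $y^{\rm new}\in L^\infty H^2$ gives $T^{-1/6-7/40}=T^{-1/3-1/120}$, which is acceptable.

We are left with $\cQ(\Pi y^{\rm old},\Pi y^{\rm old})$.

\subsection{Localization of the old waves}
On $I_T$ we have $y^{\rm old}=e^{-itL}f$, where $f=e^{it_0L}U^{-1}\zeta(t_0)$ for some $t_0\le2T^{7/10}$. Differentiating in $\xi$ and using \eqref{a2}, we get $\|\la x\ra\Pi f\|_2\lesssim\mu^{-2}T^{7/10}$. Let $\Pi'$ be a slightly wider version of $\Pi$, and set
\[
f'=\chi(|x|/T^{0.98})\,\Pi f,\qquad\phi=e^{-itL}\Pi'f' .
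\]
Then $\|\Pi f-\Pi'f'\|_{H^2}\lesssim\mu^{-4}T^{-0.28}\le T^{-0.27}$. By the Strichartz estimate, $\Pi y^{\rm old}-\phi$ is $O(T^{1/12-0.27})=O(T^{-1/6-0.02})$ in $L^3(I_T;W^{2,3})$. So we may replace $\Pi y^{\rm old}$ by $\phi$, and $\|\phi\|_{L^3(I_T;W^{2,3})}\lesssim T^{-1/6}$. Since $\|\partial_t\phi\|_3\lesssim\mu^{-2}\|\phi\|_3$, Sobolev's inequality in time gives
\begin{equation}\label{phi}
\|\phi\|_{L^q(I_T;L^3)}\lesssim\mu^{-1}T^{-1/6},\qquad3\le q\le\infty .
\end{equation}
The part of $\cQ(\phi,\phi)$ with output frequency $|\xi|\le\mu$ is acceptable, thanks to the factor $U^{1/12}$ and to $\mu^{1/12}=T^{-\delta}$. We remove it with a smooth cutoff, so that only output frequencies $|\xi|\ge\mu/2$ remain.

Decompose $\phi=\sum_j\phi_j$ by a smooth partition of unity into $O(\mu^{-21})$ frequency cubes of side $\mu^6$ and centers $\xi_j$. Then $\phi_j(t)$ is the convolution of $f'$ with an oscillatory integral whose phase is $x\cdot\xi-t\omega(\xi)$. In the variable $\eta=\mu^{-6}(\xi-\xi_j)$ this phase equals
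\[
\text{const}+\mu^6\big(x-t\nabla\omega(\xi_j)\big)\cdot\eta+O(T\mu^{11}),
\]
where the error bound holds for all derivatives. We have $T\mu^{11}\ge T^{1/2}$, and $f'$ is supported in $|x|\le2T^{0.98}\le2T\mu^5$. Repeated integration by parts shows that, for $t\in I_T$, the functions $\phi_j$ and $U\phi_j$ are $O(T^{-100})$ in $H^3$ outside the ball
\[
|x-t\nabla\omega(\xi_j)|\le CT\mu^5 .
\]

As a function of $\rho=|\xi|$, $\omega$ satisfies $\omega'\ge\rho$ and $\omega''\gtrsim\min(\rho,1)$. Hence $|\nabla\omega(\xi_j)-\nabla\omega(\xi_{j'})|\gtrsim\mu|\xi_j-\xi_{j'}|$. If $|\xi_j-\xi_{j'}|\ge C'\mu^4$, the two balls are therefore disjoint, and the sum of all such terms $\cQ(\phi_j,\phi_{j'})$ is acceptable.

\subsection{End of the proof}
Now let $|\xi_j-\xi_{j'}|\le C'\mu^4$, and expand the real and imaginary parts in $\cQ(\phi_j,\phi_{j'})$. The mixed products $\phi_j\overline{\phi_{j'}}$ and $\overline{\phi_j}\phi_{j'}$ have frequency $O(\mu^4)$, so the output cutoff annihilates them. In Duhamel's formula the two unmixed products carry the phases
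\[
\Phi_\pm=\omega(\xi+\xi')\pm\big(\omega(\xi)+\omega(\xi')\big),\qquad|\xi-\xi'|\lesssim\mu^4 .
\]
We have
\[
\omega(2\xi)-2\omega(\xi)=\frac{6|\xi|^3}{\la2\xi\ra+\la\xi\ra}\gtrsim\mu^3\la\xi\ra,
\]
and replacing $\xi'$ by $\xi$ changes $\Phi_\pm$ by $O(\mu^4\la\xi\ra)$. Hence $|\Phi_\pm|\gtrsim\mu^3$.

Because $\phi$ is a free wave, the time integral can be computed exactly. If $\tau_1,\tau_2$ are the endpoints of $I_T^*$, the remaining Duhamel term is
\[
1_{I_T^*}\Theta(t)-1_{t\ge\tau_1}e^{-i(t-\tau_1)L}\Theta(\tau_1)+1_{t\ge\tau_2}e^{-i(t-\tau_2)L}\Theta(\tau_2).
\]
Here $\Theta$ is a sum of $O(\mu^{-42})$ bilinear multipliers applied to $(\phi,\phi)$ or $(\bar\phi,\bar\phi)$, whose symbols are those above divided by $i\Phi_\pm$. The symbols are compactly supported. Their derivatives up to order seven are $O(\mu^{-C})$, so their kernels are $O(\mu^{-C})$ in $L^1(\R^6)$. With Bernstein's inequality we get, for an absolute exponent $C_0$,
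\[
|\Theta(t)|_a\lesssim\mu^{-C_0}\|\phi(t)\|_3^2,\qquad\tfrac32\le a\le6 .
\]
By \eqref{phi}, \eqref{l3} and the definition \eqref{norm}, each of the three terms has $[\,\cdot\,]_T$ norm
\[
\lesssim\mu^{-C_0-2}\,T^{1/4+\delta-1/3}.
\]
This is $O(1)$ once $\nu$ is fixed so that $(C_0+3)\nu\le1/12$. \qed

\section{Scattering of the field}

We complete the proofs of Theorems \ref{thm3} and \ref{thm5}. Let $s=2$ if $d=3$, and $s=d$ if $d\ge5$. We have shown that $v(t)\to P_\infty$.

First, $e^{itL}\zeta(t)$ has a limit $z_+$ in $H^s$. For $d\ge5$, all the sources in \eqref{zeta} have finite dual Strichartz norm on $[0,\infty)$, by \eqref{bv}, \eqref{F} and \eqref{var}. For $d=3$, the function $e^{itL}y_T(t)$ is constant after time $2T-1$ and is $O(T^{-1/4})$ in $H^2$. So even $e^{itL}y(t)$ converges.

Next, $\|r(t)\|_\infty\to0$. By density and Lemma \ref{disp}, a free wave with data in $H^s$ tends to zero in $L^\infty$ and in $W^{1,p}$, and also in $W^{j_*,d/2}$ if $d\ge5$. For $d\geq5$ we use $\|r\|_\infty\lesssim\|\zeta\|_{W^{j_*,d/2}}$. For $d=3$ we use $\|r\|_\infty\le\|y\|_\infty+\|Uy\|_\infty+\|w\|_\infty$ and absorb the last term.

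Now $r$ is bounded in $L^p$ with $p<4$ if $d\ge5$, and in $L^2$ if $d=3$. Hence $\|r\|_4\to0$. So $2\Re(\bar\Psi r)+|r|^2$ tends to zero in $L^2$. It is bounded in $H^s$, and therefore $w\to0$ in $H^s$. By \eqref{rw},
\[
\|r^\sharp(t)-e^{-itL}z_+\|_{H^s}\to0 .
\]
In particular $\|r\|_{1,p}\to0$, and \eqref{modest} gives $P(t)\to P_\infty$. Finally, Proposition \ref{tw}(a) allows us to replace $\Psi_{v(t)}$ by $\Psi_{P_\infty}$. \qed

\appendix
\section{Linear estimates and multiplier bounds}

The following is \cite[Theorem 2.1]{GNT1}, after rescaling and the usual embeddings between Besov and Lebesgue spaces.

\begin{lemma}\label{disp}
Let $d\geq3$, $2\le q\le\infty$ and $\vartheta=\frac12-\frac1q$. Then
\[
\|e^{-itL}\Delta_kf\|_q\lesssim|t|^{-d\vartheta}\|U^{(d-2)\vartheta}\Delta_kf\|_{q'},
\]
and $\Delta_k$ can be omitted if $q<\infty$. If $p_j,q_j\geq2$, $\frac2{p_j}+\frac d{q_j}=\frac d2$ and $s_j=\frac{d-2}2\big(\frac12-\frac1{q_j}\big)$, then
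\[
\|U^{-s_1}e^{-itL}f\|_{L^{p_1}L^{q_1}}\lesssim\|f\|_2,\qquad\|U^{-s_1}\cI F\|_{L^{p_1}L^{q_1}}\lesssim\|U^{s_2}F\|_{L^{p_2'}L^{q_2'}}.
\]
\end{lemma}
We use the pairs $(\infty,2)$, $(2,p)$ and, for $d=3$, $(4,3)$. Their gains $s_j$ are $0$, $1/p$ and $1/12$.

\begin{lemma}\label{mult}
Let $d\ge5$, $v,v'\in\mathbb V$ and $\kappa=\kappa_v$.

{\rm(i)} The symbol $b_v$ is supported in a subset of $\{|\xi|\lesssim\kappa\}$ of measure $O(\kappa^{2d-1})$, and
\begin{equation}\label{bk}
\|\Delta_kb_v(D)f\|_a\lesssim(k^d\kappa^{d-1})^{1-1/a}\|f\|_{\cB^0},\qquad1\le a\le\infty .
\end{equation}
Consequently, for every $j$ and every $a\geq2$,
\begin{equation}\label{bv}
\|U^{1+1/p}b_v(D)f\|_{W^{j,p'}}+\|b_v(D)f\|_{W^{j,a}}\lesssim_j\kappa^{d-1}\|f\|_{\cB^0}.
\end{equation}

{\rm(ii)} If $\|f\|_{\cB^\ell\cap H^\ell}\le1$, then
\begin{gather*}
\|\sigma_v(D)f\|_{H^\ell\cap W^{\ell,p'}}+\|b_v(D)f\|_{p'}\lesssim1,\\
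\|(\sigma_v-\sigma_{v'})(D)f\|_{H^\ell}+\|(b_v-b_{v'})(D)f\|_{p'}\lesssim|v-v'| .
\end{gather*}
\end{lemma}
\begin{proof}
Let $v$ lie along the first axis, and let $\theta$ be the angle between $\xi$ and that axis. Then
\begin{equation}\label{Dlow}
D_v+\kappa^2\ge|\xi|^2+\sin^2\theta .
\end{equation}
Let $h$ be smooth and vanish on $[8,\infty)$, and let $\kappa\le\lambda\lesssim1$, $\lambda>0$. Then $h(D_v/\lambda^2)$ is supported where $|\xi|,\sin\theta\le3\lambda$. On the piece $|\xi|\simeq k$, put $\xi=(k\eta_1,k\lambda\eta')$ and $q=\eta_1^2+\lambda^2|\eta'|^2$. There $q\simeq1$, $|\eta|\lesssim1$, and
\[
\frac{D_v}{\lambda^2}=\frac{k^2}{\lambda^2}q+\frac{1-|v|^2}{\lambda^2}+\frac{|v|^2|\eta'|^2}{q}
\]
takes values in $[-1,8]$ and has bounded derivatives in $\eta$. By scaling, the kernel of this piece has $L^a$ norm $O\big((k^d\lambda^{d-1})^{1-1/a}\big)$. Taking $h=\chi$ and $\lambda=\kappa$ gives \eqref{bk}. Summing over $k\lesssim\kappa$ gives \eqref{bv}, since $1+2d/p=d-1$.

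For (ii), note that at large frequencies $\sigma_v$ and $\partial_v\sigma_v$ are standard symbols of order $-2$. At bounded frequencies write
\[
\sigma_v=\sum_\lambda\lambda^{-2}h(D_v/\lambda^2),\qquad h(t)=\frac{\chi(t/4)-\chi(t)}t,
\]
where $\lambda=\kappa,2\kappa,4\kappa,\dots$, or $\lambda\in2^{\mathbb Z}$ if $\kappa=0$. Only $\lambda\lesssim1$ contributes. Summing over $k\lesssim\lambda$, each term contributes $O(\lambda^{(2d-1)/p-2})$ in $L^{p'}$. This is summable since $(2d-1)/p>2$, and the $L^2$ bound follows from Bernstein's inequality.

For $\xi\ne0$, both symbols are smooth in $v$. The derivative $\partial_vb_v$ is a sum of terms $\kappa^{-2}h(D_v/\kappa^2)$ times symbols homogeneous of degree zero. So it contributes $O(\kappa^{(2d-1)/p-2})=O(1)$ in $L^{p'}$. On the support of $\sigma_v$ we have $D_v\ge\kappa^2$, so \eqref{Dlow} gives $|\partial_v\sigma_v|\lesssim(|\xi|^2+\sin^2\theta)^{-2}$. This is locally square integrable, uniformly in $v$, because
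\[
\int_0^1\!\!\int_0^1\frac{\rho^{d-1}\theta^{d-2}}{(\rho^2+\theta^2)^4}\,d\rho\,d\theta<\infty\quad\text{for }d\ge5 .
\]
Since $\|\hat f\|_\infty\lesssim\|f\|_{\cB^0}$, integrating along the segment from $v$ to $v'$ finishes the proof.
\end{proof}

\end{document}
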